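\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\age}{age}
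\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The largest unirational subvarieties of $\mathcal{M}_{g,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H10, 14H51, 14M20, 14E08}
\keywords{Pointed curves, Hurwitz space, Unirationality, Kodaira dimension}

\begin{abstract}
Schreyer asked for the largest dimension of a unirational family of curves of large genus $g$. We answer this question up to an additive constant for curves with $n$ marked points, $2g\le n\le 3g+5$ and $g\ge 1500$: the maximum lies between $2g+n-1$ and $2g+n+31$. More precisely, a subvariety of $\sM_{g,n}$ of dimension at least $2g+n$ is of general type unless its curves are covers of $\PP^1$ of degree at most $18$.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space of pointed curves
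$$
\sM_{g,n}=\{(C,x_1,\ldots,x_n)\mid C \hbox{ smooth of genus } g,\ x_i\in C \hbox{ distinct}\}
$$
has dimension $3g-3+n$. It is related to the Hurwitz space $\sH_{g,d}$ of simply branched covers $C\to\PP^1$ of degree $d$ by the forgetful maps
$$
\xymatrix{
& \sM_{g,n}\ar[d]\\
\sH_{g,d}\ar[r] & \sM_g .
}
$$
For $d\le \frac{g+2}{2}$ the image of the horizontal map has dimension $2g+2d-5$. Its closure consists of the curves of gonality at most $d$.

\begin{definition}
We denote by $u(g,n)$ the largest dimension of a unirational subvariety of $\sM_{g,n}$, and by $r(g,n)$ the largest dimension of a uniruled one.
\end{definition}

Thus $u(g,n)$ is the number of moduli that can be reached by equations with free parameters. In small genus one can often reach all moduli. Damadi and Schreyer \cite{DS} completed the proof that all Hurwitz spaces of genus $g\le 9$ are unirational, and Keneshlou and Tanturri \cite{KT} list and extend the known cases for $\sM_{g,n}$. For large $g$ the space $\sM_g$ is of general type by the work of Harris, Mumford and Eisenbud \cite{HM}, \cite{EH}, and only proper subvarieties can be parameterized. The problem of finding $u(g,0)$ and $r(g,0)$ for large $g$ is due to Schreyer, see \cite{CC} and \cite{F}.

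Covers of small degree give the lower bounds
$$
\left\{
\begin{array}{lll}
u(g,0)\ge 2g+5 & \hbox{for } g\ge 8 & \hbox{(pentagonal curves \cite{AC}),}\\
u(g,n)\ge 2g+n-1 & \hbox{for } n\le 3g+5 & \hbox{(hyperelliptic curves),}\\
r(g,n)\ge 2g+n-1 & \hbox{for } n\le 4g+4 & \hbox{(hyperelliptic curves \cite{Be}).}
\end{array}
\right.
$$
All these families have codimension about $g$. Castorena and Ciliberto \cite{CC} showed that for $g\ge 22$ the curves in one linear system on a surface have at most $2g+1$ moduli. For arbitrary subvarieties, Farkas proved the following analogue of a theorem of Weissauer \cite{We} on abelian varieties.

\begin{theorem}[Farkas, {\cite[Corollary 1.4]{F}}]
For $g\ge 1250$ we have
$$r(g,0)\le 3g-4-\left\lfloor \frac{g-1}{1250}\right\rfloor .$$
\end{theorem}

Since $C^n$ contains no rational curves, this bounds the codimension of uniruled subvarieties of $\sM_{g,n}$ as well, by about $g/1250$.

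We show that the true codimension is $g+O(1)$ once there are $2g$ marked points. For $g\ge 1500$ we obtain
$$
2g+n-1\ \le\ u(g,n)\ \le\ 2g+n+31 \qquad\hbox{for } 2g\le n\le 3g+5,
$$
and the same bounds for $r(g,n)$ for $2g\le n\le 4g+4$. In these ranges every uniruled family which is larger than the hyperelliptic one consists of curves of gonality at most $18$. See Theorem \ref{main} and Corollary \ref{cor}, which also treats Hurwitz spaces with an ordered fiber. We do not settle the original case $n=0$.

Our approach is an adjunction formula in which marked points pay for the conormal bundle. A conormal vector to a subvariety $V\subset\sM_g$ is a quadratic differential, so it can be evaluated at a point of the curve. If $V$ has codimension $c$, then $2c$ points suffice to turn pluricanonical forms on $\Mbar_g$ into pluricanonical forms on the space of pointed curves over $V$, however singular $V$ may be. It remains to see that the canonical class of $\Mbar_g$ is positive on $V$. For this we expand sections along the diagonal of $C\times C$.

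Several ingredients come from earlier work. Evaluation determinants on $\sM_{g,n}$ were used by Logan \cite{L}. Ages of automorphisms enter as in \cite{HM} and \cite{F}. The expansion along the diagonal is given by Wahl's higher Gaussian maps \cite{Wa}, and we derive an inequality from it in the spirit of Cornalba and Harris \cite{CH}. The link between pencils and ample classes on the square of a curve appears in the work of Kouvidakis \cite{Kou}.

\section{Preliminaries and Notations}

We work over $\mathbb C$ and assume $g\ge 4$. Subvarieties are irreducible, and a variety is of general type if a smooth projective model is. Let $\pi\colon \sC\to\Mbar_g$ be the universal curve over the stack of stable curves, $\omega$ its relative dualizing sheaf, and $\EE_k=\pi_*\omega^k$. We write $\lambda$ for the Hodge class, $\delta_i$ for the class of the boundary divisor $\Delta_i$ on the stack, $\delta=\sum\delta_i$ and $\kappa=12\lambda-\delta$. We also regard these as $\QQ$-Cartier classes on the coarse space, and use the same letters for their pull-backs. Recall from \cite{HM} that
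\begin{equation}\label{mumford}
c_1(\EE_k)=\lambda+\binom k2\kappa,\qquad
\EE_2=\Omega_{\Mbar_g}(\log\delta)\supset\Omega_{\Mbar_g}.
\end{equation}
In particular $c_1(\EE_2)=13\lambda-\delta$.

\begin{proposition}[{\cite[Theorem 4.3]{Ko}}]\label{nef}
For $k\ge 2$ the bundle $\EE_k$ is nef on the base of every family of stable curves over a complete curve.
\end{proposition}

\begin{proposition}[\cite{CGT}]\label{end}
Let $V\subset\sM_g$ be a subvariety with $\dim V>2g-2$. Then the Jacobian of a very general curve $C$ in $V$ satisfies $\End J(C)=\ZZ$.
\end{proposition}

By \cite{BDPP}, a divisor class on a smooth projective variety is pseudoeffective if it has nonnegative degree on the members of all covering families of curves. By \cite{V}, a family of curves of genus at least two over a variety of general type is of general type. Finally, the irreducible plane curves of degree $d$ and geometric genus $g$ depend on $3d+g-1$ parameters \cite{H}, so their normalizations have at most $3d+g-9$ moduli.

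We will also need ages. Let $Z$ be a polydisc with coordinates $t,y_2,\ldots,y_m$ and let $D=\{t=0\}$. Let $Z'\to Z$ be the cover $t=v^N$, let $D'=\{v=0\}$, and let $\sigma$ be the deck transformation with $\sigma^*v=\zeta v$, where $\zeta=e^{2\pi i/N}$. We normalize the order of vanishing along $D'$ by $\ord t=1$. Near the origin, an equivariant vector bundle $A$ on $Z'$ has a basis $a_1,\ldots,a_r$ with $\sigma^*a_j=\zeta^{k_j}a_j$ and $0\le k_j<N$. Put
$$
\age A=\frac1N\sum_j k_j .
$$
The age is nonnegative and additive in exact sequences of bundles. For a line bundle $L$ we have $\age L^2\le 2\age L$. The bundle $\Omega_{Z'}(\log D')$ is the pull-back of $\Omega_Z(\log D)$, so it has age zero.

\begin{lemma}\label{age}
If $\varphi\colon A\to B$ is an equivariant homomorphism of bundles of the same rank, then
$$\ord\det\varphi\ge\age A-\age B .$$
\end{lemma}

\begin{proof}
Choose bases as above, with exponents $k_j$ for $A$ and $l_i$ for $B$. A nonzero matrix entry $\varphi_{ij}$ has an order in $v$ which is nonnegative and congruent to $k_j-l_i$ modulo $N$. Since $k_j-l_i<N$, this order is at least $k_j-l_i$. Now expand the determinant.
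\end{proof}

\begin{proposition}[{\cite[Theorem 2]{HM}}]\label{RT}
Let $\sigma$ be an automorphism of order $N>1$ of a stable curve $C_0$ of genus $g\ge 4$, and let $\zeta$ be a primitive $N$-th root of unity. Write the eigenvalues of $\sigma$ on the cotangent space of $\Def(C_0)$ as $\zeta^{k_j}$ with $0\le k_j<N$. Then $\sum k_j/N\ge 1$, unless $C_0$ has an elliptic tail outside of which $\sigma$ is the identity. In the exceptional case $C_0\in\Delta_1$ and $N\le 6$.
\end{proposition}

\section{Construction}

Let $V\subset\sM_g$ be a subvariety of codimension $c$ whose general curve has no automorphisms. Let $V^\circ$ be the set of smooth points of $V$ which correspond to curves without automorphisms, and let $V_m$ be the preimage of $V^\circ$ in $\sM_{g,m}$. On $V_m$ denote by
\begin{itemize}
\item $L_i$ the cotangent line at the $i$-th marked point, and
\item $P\subset\EE_2$ the pull-back of the conormal bundle of $V^\circ$ in $\sM_g$.
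\end{itemize}
Then $P$ has rank $c$, and the canonical bundle of $V_m$ is
\begin{equation}\label{can}
K_{V_m}=\det\EE_2\otimes(\det P)^{-1}\otimes L_1\otimes\cdots\otimes L_m .
\end{equation}
Since $V$ is arbitrary, we know nothing about the class of $\det P$. For $m=2c$ we can eliminate it as follows.

\begin{enumerate}
\item Divide the marked points into the groups $x_1,\ldots,x_c$ and $x_{c+1},\ldots,x_{2c}$.
\item Evaluate the quadratic differentials in $P$ on each group:
$$P\to L_1^2\oplus\cdots\oplus L_c^2,\qquad P\to L_{c+1}^2\oplus\cdots\oplus L_{2c}^2 .$$
\item Take the determinants $e_1$ and $e_2$ of these maps. They are not identically zero, because $c$ general points of a curve impose independent conditions on any $c$-dimensional space of sections of a line bundle.
\item Put $e=e_1e_2$. By \eqref{can} this is a section of $K_{V_{2c}}^2\otimes(\det\EE_2)^{-2}$.
\end{enumerate}

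Choose a smooth projective compactification $X$ of $V_{2c}$ with a morphism to the coarse space of $\Mbar_g$. The main point is that the poles of $e$ on $X$ satisfy a bound which does not depend on $V$.

\begin{proposition}\label{adjunction}
The class $K_X-(13\lambda-2\delta-5\delta_1)$ is represented by an effective $\QQ$-divisor on $X$.
\end{proposition}

\begin{proof}
The $\QQ$-divisor $\frac12\operatorname{div}e$ represents $K_X-(13\lambda-\delta)$. It is effective on $V_{2c}$. So we have to show that
\begin{equation}\label{goal}
\tfrac12\ord e+\ord\delta+5\ord\delta_1\ge 0
\end{equation}
along every prime divisor $D\subset X\setminus V_{2c}$.

Let $Z$ be a small polydisc around a general point of $D$, and let $C_0$ be the stable curve of genus $g$ at this point. Then $Z$ maps to $\Def(C_0)/\Aut(C_0)$, and $Z\setminus D$ maps to the part over which the group acts freely. Let $\sigma\in\Aut(C_0)$ be the monodromy around $D$ and $N$ its order. On the cover $Z'\to Z$ of degree $N$ we get an equivariant map $Z'\to\Def(C_0)$. All orders below are computed on $Z'$. Since the point of $D$ is general, the marked points extend to equivariant maps $x_i$ from $Z'$ to the universal curve $\sC$ over $\Def(C_0)$. They may meet each other and pass through nodes.

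Let $\sQ$ be the pull-back of $\EE_2$ to $Z'$, and extend $L_i$ as $x_i^*\omega$. The total space $\sC$ is smooth, its singular fibers form a normal crossing divisor, and we have the exact sequence
$$
0\longrightarrow\pi^*\EE_2\longrightarrow\Omega_{\sC}(\log\pi^*\delta)\longrightarrow\omega\longrightarrow 0 .
$$
Pull it back by each $x_i$ and identify the $2c$ copies of $\sQ$ in the direct sum. This gives an equivariant bundle $\sF$ with
$$
0\longrightarrow\sQ\longrightarrow\sF\longrightarrow L_1\oplus\cdots\oplus L_{2c}\longrightarrow 0 .
$$
Pull-back of logarithmic forms defines $\rho\colon\sF\to\Omega_{Z'}(\log D')$. Outside $D'$ this is the restriction of forms from $\sM_{g,2c}$ to $V_{2c}$, so it is surjective there with kernel $P$. We extend $P$ over $D'$ as $\ker\rho$. Then $P\subset\sQ$, because $\sF/\sQ$ is torsion free. The quotient $\sF/P$ is torsion free as well, hence locally free at our general point.

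Let $j$ be the determinant of $\sF/P\to\Omega_{Z'}(\log D')$. The determinant of the target is the pull-back of $K_X+D$. Therefore
\begin{equation}\label{orde}
\tfrac12\ord e=\ord j-1+\tfrac12(\ord e_1+\ord e_2),
\end{equation}
where $e_1,e_2$ are formed with the extended bundles. The evaluation maps $\sQ\to L_i^2$ are regular and equivariant. Lemma \ref{age} gives
\begin{align*}
\ord j&\ge\age\sQ+\textstyle\sum_i\age L_i-\age P,\\
\ord e_1+\ord e_2&\ge 2\age P-2\textstyle\sum_i\age L_i .
\end{align*}
The ages of $P$ and of the $L_i$ cancel in \eqref{orde}, and we are left with
\begin{equation}\label{cancel}
\tfrac12\ord e\ge\age\sQ-1 .
\end{equation}
We distinguish four cases.

\emph{$N=1$ and $C_0$ is smooth.} Then $\rho$ takes values in $\Omega_Z$, so $\ord j\ge 1$. Hence $\ord e\ge 0$ by \eqref{orde}.

\emph{$N=1$ and $C_0$ is singular.} Then $\ord\delta\ge 1$, and \eqref{goal} follows from \eqref{cancel}.

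\emph{$N>1$ and $\sigma$ is exceptional in Proposition \ref{RT}.} Then $\ord\delta\ge\ord\delta_1\ge\frac16$, and again \eqref{goal} follows from \eqref{cancel}.

\emph{$N>1$ and $\sigma$ is not exceptional.} Then the pull-back $A$ of $\Omega_{\Def(C_0)}$ has age at least one. By \eqref{mumford} the determinant of the inclusion $A\to\sQ$ is an equation of the boundary. Lemma \ref{age} gives $\ord\delta\ge 1-\age\sQ$. Together with \eqref{cancel} this proves \eqref{goal}.
\end{proof}

Next we look for a condition on a single curve of $V$ which makes $13\lambda-2\delta-5\delta_1$ positive. We call a smooth curve $C$ \emph{good} if
$$K_{C\times C}-35\,\Delta$$
is ample, where $\Delta\subset C\times C$ is the diagonal.

\begin{proposition}\label{slope}
Consider a family of stable curves over a smooth connected complete curve $B$. If one fiber is good, then
$$\deg_B\,(6.499\,\lambda-\delta-4\delta_1)\ge 0 .$$
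\end{proposition}

\begin{proof}
We first work over the open substack $\sU\subset\Mbar_g$ of curves with at most one node. Let $\sI$ be the ideal of the diagonal in $\sC\times_{\sU}\sC$, and let $\sJ\subset\sO_{\sC}$ be the ideal of the locus of nodes. Then $\sI/\sI^2=\Omega_\pi=\sJ\omega$. Near a node $zw=s$ the fiber product is the hypersurface
$$w_1(z_1-z_2)+z_2(w_1-w_2)=0 .$$
So the associated graded ring of $\sI$ is $\sO_{\sC}[\xi,\eta]/(w\xi+z\eta)$, which is the Rees algebra of $\sJ=(z,w)$. Hence
$$\sI^i/\sI^{i+1}=\sJ^i\omega^i\qquad\hbox{for all } i .$$
These sheaves are flat over $\sU$.

Let $m\ge 2$ and $\sG_i=\pi_*(\sJ^i\omega^{2m+i})$. We claim that $\sJ^i\omega^{2m+i}$ has no $H^1$ on any fiber. This is clear for $i=0$ and for smooth fibers. For $i\ge 1$ and a nodal fiber, the restriction modulo torsion is the direct image of
$$\omega_{\widetilde C}^{2m+i}\big(2m(p+q)\big),$$
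where $\widetilde C$ is the normalization and $p,q$ lie over the node. Every component of $\widetilde C$ has positive genus and contains $p$ or $q$, so the claim follows. Thus $\sG_i$ is a vector bundle, and $\EE_{2m+i}/\sG_i$ has length $\binom{i+1}2$ along each boundary divisor. By \eqref{mumford},
$$
c_1(\sG_i)=\lambda+\binom{2m+i}2\kappa-\binom{i+1}2\delta .
$$

Let $\sG$ be the direct image on $\sU$ of $(\omega^m\boxtimes\omega^m)\otimes\sO/\sI^{35m}$. It is a vector bundle, its formation commutes with base change, and it is filtered by the $\sG_i$ with $0\le i<35m$. Summing over $i$ we find $c_1(\sG)=a\lambda-b\delta$ with
$$
a=\frac{m^3}{6}\cdot 12\,(37^3-2^3)+O(m^2),\qquad
b=\frac{m^3}{6}\,(37^3-2^3+35^3)+O(m^2).
$$
The ratio $a/b$ tends to $607740/93520=6.4985\ldots$

Let $C$ be a good fiber. Fix $m$ so large that $b>0$, $a<6.499\,b$ and
$$H^1\big(C\times C,\ m(K_{C\times C}-35\Delta)\big)=0 .$$
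Then the restriction map $\EE_m\otimes\EE_m\to\sG$ is surjective at $C$. Let $r$ be the rank of $\sG$. The stack $\Mbar_g$ is smooth and the complement of $\sU$ has codimension two. So $\det\sG$ extends to a line bundle $M$ on $\Mbar_g$, and we obtain a homomorphism
$$
\Phi\colon\ \textstyle\bigwedge^r(\EE_m\otimes\EE_m)\longrightarrow M
$$
on $\Mbar_g$ which does not vanish at $C$. Let $\nu$ be its order of vanishing along $\Delta_1$, and regard $\Phi$ as a map to $M(-\nu\Delta_1)$. The source is nef by Proposition \ref{nef}. Therefore
$$a\lambda-b\delta-\nu\delta_1$$
has nonnegative degree on every complete irreducible curve on which this map is not identically zero.

We apply this twice. First attach a general pencil of plane cubics, at one of its base points, to a general pointed curve of genus $g-1$. This family passes through a general point of $\Delta_1$. It has $\lambda=1$, $\delta_0=12$, $\delta_1=-1$ and $\delta_i=0$ for $i\ge 2$. Hence $a-11b+\nu\ge 0$, and so $\nu\ge 4b$. Then apply it to $B$, on which $\lambda$ and $\delta_1$ have nonnegative degree.
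\end{proof}

\begin{proposition}\label{good}
Let $g\ge 1500$ and let $V\subset\sM_g$ be a subvariety with $\dim V\ge 2g$. Then a very general curve $C$ in $V$ is good or has gonality at most $18$.
\end{proposition}

\begin{proof}
By Proposition \ref{end} we have $\End J(C)=\ZZ$. So the N\'eron--Severi group of $C\times C$ is generated by $\Delta$ and the fibers $F_1=\{x\}\times C$ and $F_2=C\times\{x\}$. The class $L=K_{C\times C}-35\Delta$ satisfies
$$
L^2=(2g-2)(4g-1369)>0,\qquad L\cdot F_i=2g-37>0,\qquad L\cdot\Delta=37(2g-2)>0 .
$$
Suppose that $C$ is not good. By the Nakai--Moishezon criterion there is an irreducible curve $\Gamma$ with $L\cdot\Gamma\le 0$. It is neither a fiber nor the diagonal. Put $\alpha=\Gamma\cdot F_1$ and $\beta=\Gamma\cdot F_2$, and assume by symmetry that $\alpha\le\beta$. For some integer $\gamma$ we have
$$\Gamma\equiv(\beta+\gamma)F_1+(\alpha+\gamma)F_2-\gamma\Delta ,$$
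and hence
$$\Gamma\cdot\Delta=\alpha+\beta+2g\gamma,\qquad \Gamma^2=2\alpha\beta-2g\gamma^2 .$$
The inequality $L\cdot\Gamma\le 0$ reads $(2g-37)(\alpha+\beta)\le 70g\gamma$. It gives $\gamma\ge 1$ and $\alpha+\beta<36\gamma$, so that
$$\alpha<18\gamma,\qquad \alpha\beta<324\gamma^2 .$$
The normalization of $\Gamma$ covers $C$ with degree $\beta$. By the adjunction and Riemann--Hurwitz formulas, $\Gamma^2+(2g-2)(\alpha+\beta)\ge(2g-2)\beta$. This means
$$
g\gamma^2\le\alpha\beta+(g-1)\alpha<324\gamma^2+18g\gamma .
$$
Thus $\gamma<18g/(g-324)<23$.

The divisor $\Gamma+\gamma\Delta$ is numerically a sum of fibers, so its line bundle is a product of pull-backs from the two factors. Therefore the divisors $\Gamma(x)+\gamma x$, $x\in C$, all lie in one complete linear system. Its degree is $\alpha+\gamma<19\gamma\le 418$. Let $r$ be its dimension. The vanishing sequence at a general point $x$ is $0,1,\ldots,r$, so $r\ge\gamma$.

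Consider the map $C\to\PP^r$ given by the moving part of this system. If it is birational onto its image, then $C$ has a plane model of degree at most $417$. Such curves have at most $g+1242<2g$ moduli, which is impossible for a very general curve in $V$. Otherwise the image has geometric genus less than $g$, and it is rational because $J(C)$ is simple. The image has degree at least $r$. So $C$ covers $\PP^1$ with degree at most $(\alpha+\gamma)/r<19$.
\end{proof}

\begin{theorem}\label{main}
Let $g\ge 1500$ and let $Y\subset\sM_{g,n}$ be a subvariety of codimension at most $\min\{n/2,\ g-3\}$. Then $Y$ is of general type, or all curves in $Y$ have gonality at most $18$.

In particular, every subvariety of $\sM_{g,n}$ of codimension at most $\min\{n/2,\ g-35\}$ is of general type.
\end{theorem}

\begin{proof}
Let $k$ be the codimension of $Y$, let $V\subset\sM_g$ be the closure of its image, and let $c\le k$ be the codimension of $V$. Then $\dim V\ge 2g$. Curves with automorphisms have at most $2g-1$ moduli, so the construction applies to $V$. The locus of curves of gonality at most $18$ is closed. Suppose that it does not contain $V$. Then a very general curve in $V$ is good by Proposition \ref{good}.

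We first show that the compactification $X$ of $V_{2c}$ is of general type. A very general member of a covering family of curves on $X$ passes through a point whose curve is good, and a finite cover of it carries a family of stable curves. By Proposition \ref{slope} and \cite{BDPP}, the class $6.499\lambda-\delta-4\delta_1$ is pseudoeffective on $X$. Now
$$
13\lambda-2\delta-5\delta_1=2\,(6.499\lambda-\delta-4\delta_1)+3\delta_1+0.002\,\lambda ,
$$
so $K_X-0.002\lambda$ is pseudoeffective by Proposition \ref{adjunction}.

The class $\lambda$ is the pull-back of an ample class under the map from $X$ to the Satake compactification of $\mathcal A_g$. By Torelli's theorem, the general fiber of this map over its image is birational to $C^{2c}$. So $K_X$ is big on the general fiber, and $K_X+t\lambda$ is big for $t\gg 0$. The class $K_X$ is a positive combination of $K_X+t\lambda$ and $K_X-0.002\lambda$. Hence it is big.

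The general fiber of $Y\to V$ is a subset of $C^n$ of dimension
$$m=n-k+c\ge k+c\ge 2c .$$
We can choose $m$ of the marked points which are algebraically independent over the function field of $V$. Forgetting the others gives a dominant, generically finite rational map $Y\dashrightarrow V_m$. The map $V_m\to V_{2c}$ is birationally a tower of families of curves of genus $g$. So $V_m$ is of general type by \cite{V}, and then so is $Y$.

For the last statement, note that $k\le g-35$ gives $\dim V\ge 2g+32$, while curves of gonality at most $18$ have $2g+31$ moduli.
\end{proof}

Let $\sH^\infty_{g,d}$ be the Hurwitz space of simply branched covers $f\colon C\to\PP^1$ which are unramified over $\infty$, together with an ordering of $f^{-1}(\infty)$.

\begin{corollary}\label{cor}
Let $g\ge 1500$.
\begin{enumerate}
\item If $2g\le n\le 3g+5$, then $2g+n-1\le u(g,n)\le 2g+n+31$.
\item If $2g\le n\le 4g+4$, then $2g+n-1\le r(g,n)\le 2g+n+31$.
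\item If $2g+1\le d\le 3g+5$, then the smallest codimension of a unirational subvariety of $\sH^\infty_{g,d}$ lies between $g-34$ and $g-2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $n\ge 2g$, Theorem \ref{main} shows that a uniruled subvariety of $\sM_{g,n}$ has codimension at least $g-34$. This gives the upper bounds in (1) and (2). The locus of $n$-pointed hyperelliptic curves has dimension $2g+n-1$. It is uniruled for $n\le 4g+4$ by \cite{Be}, which proves (2).

For (1) we recall why it is unirational for $n\le 3g+5$. The hyperelliptic curves are the smooth members of the linear system $\PP^{3g+5}$ of curves of bidegree $(2,g+1)$ on $\PP^1\times\PP^1$. On such a member, $n\le 3g+5$ general points impose independent conditions on the system. So the irreducible variety of smooth members with $n$ marked points is birational to a projective bundle over $(\PP^1\times\PP^1)^n$.

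For (3), a cover with poles $x_1,\ldots,x_d$ is a section of $\sO_C(x_1+\cdots+x_d)$. For $d\ge 2g+1$ this line bundle is nonspecial and very ample, and a general pencil through the reduced divisor $\sum x_i$ is simply branched. Thus $\sH^\infty_{g,d}$ is an open subset of a vector bundle over $\sM_{g,d}$, and it meets every fiber. The preimage of the hyperelliptic locus is unirational of codimension $g-2$. Conversely, a unirational subvariety of $\sH^\infty_{g,d}$ has a unirational image in $\sM_{g,d}$ of no larger codimension. By (1) this codimension is at least $g-34$.
\end{proof}

\begin{remark}
The numbers $18$ and $31$ come from the coefficient $35$ in the definition of a good curve, which is the least integer for which the proof of Proposition \ref{slope} yields a slope below $13/2$. We do not expect them to be optimal. With fewer marked points the construction still gives a bound. For example, a uniruled subvariety of $\sM_{g,g}$ has codimension greater than $g/2$ for $g\ge 1500$. For $n=0$ there are no points at which to evaluate the conormal bundle, and it remains open whether $r(g,0)=2g+O(1)$.
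\end{remark}

\end{document}
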